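\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\newcommand{\vin}{v_{\rm in}}
\newcommand{\cE}{\mathcal E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\bS}{\mathbf S}
\newcommand{\bz}{\mathbf z}
\newcommand{\by}{\mathbf y}
\newcommand{\br}{\mathbf r}
\newcommand{\bg}{\mathbf g}

\title{Reflection of sine-Gordon kinks by attractive defects:\\ The two-bounce resonance in the field equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The two-bounce resonance of a sine-Gordon kink with a defect has been seen in simulations and explained with finite-dimensional models. We prove that it occurs in the partial differential equation $u_{tt}-u_{xx}+\sin u=V(x)\sin u$. The defect is a wide attractive well, of any depth less than one, with a faint ripple at the bottom. We derive from the PDE, with error bounds, a separatrix map that includes the loss to radiation. The map gives an explicit critical velocity and arbitrarily many two-bounce windows. It gives $N$-bounce windows whenever $(N-1)\theta<1$, where $\theta$ is an explicit ratio of radiated to trapped energy. Escape is proved for all time. The two-bounce windows persist for finite arrays of weak point impurities.
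\end{abstract}

\section{The two-bounce resonance}

A kink that runs into an attractive defect can be sent back the way it came. Fei, Kivshar and V\'azquez~\cite{FKV} observed this in simulations of
\begin{equation}\label{pde}
u_{tt}-u_{xx}+\sin u=V(x)\sin u
\end{equation}
with a point impurity $V=\epsilon\delta(x)$. Kinks faster than a critical velocity $v_c$ passed, and most slower ones were captured. In certain windows of velocities, however, the kink crossed the defect twice and left. Piette and Zakrzewski~\cite{PZ} saw similar reflections from square wells. The accepted explanation goes back to Campbell, Schonfeld and Wingate~\cite{CSW}: the first encounter stores energy in a localized oscillation, and the second recovers it if the phase is right.

Goodman and Haberman~\cite{GH04} made this quantitative for a two-mode ODE model. By formal asymptotics they found $v_c$, windows with two or more bounces, and the resonance law
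\begin{equation}\label{GHlaw}
v_n^2=v_c^2-\frac{\Omega_0^2}{4n^2},
\end{equation}
where $\Omega_0$ is the frequency of the defect mode. They later recast the analysis as a separatrix map~\cite{GH07}. Such maps, with phenomenological loss terms, remain in use~\cite{CMS}. Gomide, Guardia and Seara~\cite{GGS} proved the formula for $v_c$ in the ODE model for small $\epsilon$, and noted that a rigorous link with the PDE is open. For the PDE with a point impurity, Moroni and Plaza~\cite{MP} study the Cauchy problem and static solutions. We know of no earlier proof that \eqref{pde} has a resonance window for any defect.

Here we obtain the critical velocity, the law \eqref{GHlaw} and the higher windows as theorems about \eqref{pde}, with radiation included. We do so for an explicit family of attractive defects, which may be arbitrarily shallow. We also obtain two-bounce windows for finite sums of point impurities. We do not treat a single point impurity. There, formal estimates of the radiation~\cite{KM} give a threshold of order $\epsilon^{3/8}e^{-\sqrt{2/\epsilon}}$, against $\epsilon e^{-\sqrt{2/\epsilon}}$ in the two-mode model. This suggests that radiation hides the resonance when $\epsilon$ is small, and it is our reason for shaping the defect.

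Several ingredients are borrowed. The division of an orbit into crossings and slow excursions follows~\cite{GH04}. Modulation with an energy--momentum functional is standard; see~\cite{St,Ma} for kinks. The emission of two waves by a kink in a periodic medium was computed formally in~\cite{MS,MT}. The B\"acklund transformation is combined with the implicit function theorem in~\cite{HW,MuP}.

Section~\ref{s:model} describes the defect and states the results. Section~\ref{s:mod} controls a kink accompanied by small waves, and section~\ref{s:vc} computes the waves. Section~\ref{s:inf} treats kinks far from the defect. Section~\ref{s:constr} joins these pieces and finds the windows, and section~\ref{s:concl} concludes.

\section{The defect and the main results}\label{s:model}

Fix $c\in(0,1)$ and a real even $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$. Put
\[
m=\sqrt{1-c^2},\qquad q=\frac mc,\qquad k_1=\frac{2c}m,\qquad \omega=\frac{1+c^2}m .
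\]
The large parameter is $L$, and the other scales are
\[
\sigma=L^{-1},\qquad \ell=L^{2/3},\qquad b=L^{-7/6},\qquad \beta=b\,\ell^{1/2}=L^{-5/6}.
\]
Thus $\beta^2\ll b\ll\sigma\ll\beta$, $b\beta=\sigma^2$ and $b^2\ell^2=\sigma$. The defect is $V=V_0+V_1$, where
\begin{equation}\label{V}
V_0(x)=c^2\min\{1,(2-|x|/L)_+\},\qquad V_1(x)=b\,\chi(x/\ell)\cos qx .
\end{equation}
For large $L$ it is nonnegative, and it is supported in $[-2L,2L]$.

A slow kink slides into the well and reaches speed $c$. It then meets the crests of $V_1$ at frequency $qc=m$, which is the frequency of a standing wave on the floor of the well. It leaves such a wave behind, and this wave acts as the defect mode. It also emits a packet of frequency $\omega>1$, which leaves the well. The two energies will be $4D$ and $4\theta D$, where
\begin{equation}\label{Dtheta}
D=\frac{\pi^2m^2}{32c^6}\sech^2\Bigl(\frac{\pi m}{2c}\Bigr)L^{-5/3},\qquad
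\theta=\frac{\omega\sech^2(\pi\omega/2c)}{m\sech^2(\pi m/2c)} .
\end{equation}
We show in section~\ref{s:vc} that $0<\theta<1$ for every $c$. Define
\[
v_c=\sqrt{(1+\theta)D}.
\]

Let $K(s)=4\arctan e^s$. The initial data are those of an exact kink:
\[
u=K(\gamma(x-X_0)),\quad u_t=-\vin\gamma K'(\gamma(x-X_0)),\quad \gamma=(1-\vin^2)^{-1/2},
\]
with any fixed $X_0\le-2L-\log^2L$. Let $Y(t)$ be the leftmost point at which $u=\pi$. A \emph{bounce} is a passage of $Y$ from one of the half-lines $x\le -L$, $x\ge L$ to the other. The kink \emph{escapes after $N$ bounces} if it makes exactly $N$ and $|Y|\to\infty$. Even $N$ means reflection. An \emph{$N$-bounce window} is a component of the interior of the set of such $\vin$. We say that the exit speed is $s+O(L^{-1})$ if $\limsup_{t\to\infty}\bigl||Y|/t-s\bigr|=O(L^{-1})$.

\begin{theorem}[Separatrix map]\label{t:map}
Fix $\eta\in(0,1)$ and an integer $J$, and let $L$ be large. For $\eta v_c\le\vin\le v_c/\eta$ there are real phases $\varphi_j$ with the following properties. Define
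\begin{equation}\label{map}
\zeta_1=1,\qquad \zeta_{j+1}=1-e^{-i\varphi_j}\zeta_j,\qquad
\cE_j=\vin^2-D\bigl(|\zeta_j|^2+j\theta\bigr).
\end{equation}
Suppose that $j\le J$ and $\cE_i\le-\eta D$ for $1\le i<j$.
\begin{itemize}
\item[(a)] If $\cE_j\ge\eta D$, the kink escapes after $j$ bounces with speed $\sqrt{\cE_j}+O(L^{-1})$. Moreover $\|u-K(\cdot-Y)\|_{H^1}=O(\beta)$ for all $t\ge0$.
\item[(b)] If $\cE_j\le-\eta D$, the kink makes at least $j+1$ bounces. On the set of such $\vin$ the phase $\varphi_j$ is continuous, and
\begin{equation}\label{phase}
\varphi_j=\frac{6mL}{c}+\frac{\pi m}{\sqrt{-\cE_j}}+O(L^{2/3}).
\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}[Windows]\label{t:win}
Fix $c\in(0,1)$ and a small $\eta>0$, and let $L$ be large.
\begin{itemize}
\item[(i)] Let $\eta v_c\le\vin\le v_c/\eta$. If $\vin^2\ge v_c^2+\eta D$, the kink passes with exit speed $\sqrt{\vin^2-v_c^2}+O(L^{-1})$. If $\vin^2\le v_c^2-\eta D$, it crosses the defect and is pulled back across it.
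\item[(ii)] For integers $n>n_0:=3mL/(\pi c)$ put
\begin{equation}\label{vn}
v_n^2=v_c^2-\frac{m^2}{4(n-n_0)^2}.
\end{equation}
Whenever $2\theta D+\eta D\le v_n^2\le v_c^2-\eta D$, there is a two-bounce window containing a velocity $v_n+O(L^{-1})$ at which the exit speed is $\sqrt{v_n^2-2\theta D}+O(L^{-1})$. Different $n$ give different windows, so there are at least a constant times $L^{5/6}$ of them.
\item[(iii)] If $N\ge2$ is fixed and $(N-1)\theta<1$, there is an $N$-bounce window that meets $(0,v_c)$.
\end{itemize}
\end{theorem}

\begin{theorem}[Point impurities]\label{t:array}
For every integer $n_*$ and every $\epsilon_0>0$ there is a finite sum $V=\sum_i\epsilon_i\delta(x-x_i)$ with $0<\epsilon_i<\epsilon_0$ for which \eqref{pde}, with a fixed starting point $X_0$, has at least $n_*$ two-bounce windows.
\end{theorem}

With $\theta=0$, \eqref{map} is the energy balance of~\cite{GH04}, and \eqref{vn} is \eqref{GHlaw} with an offset. The error $O(L^{-1})$ is small compared with $v_c$ but exceeds the spacing of the $v_n$. Formula \eqref{vn} therefore describes the distribution of the windows and does not resolve them one by one.

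Below, implied constants may depend on $c,\chi,\eta,J$, but not on $L$, $\vin$ or $X_0$. A \emph{negligible} quantity is one that is $O(e^{-\sqrt L})$. The norm $\|\cdot\|$ is that of $H^1\times L^2$. Since $V$ is Lipschitz, solutions are global, $(u-K,u_t)$ stays in $H^2\times H^1$, and
\[
E=\int\tfrac12u_t^2+\tfrac12u_x^2+h(1-\cos u)\,dx,\qquad h=1-V,
\]
is conserved. For our data $E=8+4\vin^2+O(\beta^4)$. We write $h_0=1-V_0$.

\section{A kink accompanied by small waves}\label{s:mod}

\subsection{The decomposition}

The kink feels the averaged well
\[
\bar V(X)=\tfrac12\int V_0(x)\sech^2(x-X)\,dx .
\]
Let $\varpi(X)=\sum e^{-|X-x_*|/2}$, summed over the four corners $x_*=\pm L,\pm2L$. Then $|\bar V'|\le\sigma$ and $|\bar V-V_0|+|\bar V''|\lesssim\sigma\varpi$. Given $X$ and $p$, put
\[
\xi=x-X,\quad \bar h=1-\bar V(X),\quad \kappa=\sqrt{\bar h+p^2},\quad v=p/\kappa,\quad
\bQ=\bigl(K(\kappa\xi),-pK'(\kappa\xi)\bigr).
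\]
This is the exact kink of velocity $v$ when $h$ is replaced by the constant $\bar h$. We work where $|\kappa-1|\le\frac1{10}$, so $|v|$ stays away from $1$. Define
\[
\bT_1=\partial_x\bQ,\quad \bT_2=\partial_p\bQ,\quad \bS=\partial_X\bQ+\partial_x\bQ,\quad
\Omega(\bz,\by)=\int z_1y_2-z_2y_1 .
\]
Call $\by$ \emph{localized of size $s$} if $|y_1|+|y_{1x}|+|y_2|\lesssim s\,e^{-|\xi|/2}$. The $\bT_i$ are localized of size $1$, and $\bS$ of size $\sigma$. The momentum $P=-\int u_xu_t$ satisfies $P(\bQ)=8p$ and $P'(\bQ)=-\Omega(\bT_1,\cdot)$. Hence $\Omega(\bT_1,\bT_2)=-8$ and $\Omega(\bT_1,\bS)=0$.

Let $W(x,t)$ be a given smooth function with
\begin{equation}\label{Wsize}
|W|+|W_x|+|W_t|\lesssim b,\qquad \|(W,W_t)\|\lesssim\beta .
\end{equation}
By the implicit function theorem we can write
\begin{equation}\label{dec}
(u,u_t)=\bQ(X,p)+(W,W_t)+\bz,\qquad \Omega(\bT_1,\bz)=\Omega(\bT_2,\bz)=0,
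\end{equation}
with $X,p$ of class $C^1$ in $t$, as long as $\bz$ is small. Put $U=Q_1+W$, and define the residual
\[
R=W_{xx}-W_{tt}-h\sin U+h_0\sin Q_1,\qquad \rho=\|R\|_{L^2}.
\]
By \eqref{Wsize} and $b\beta=\sigma^2$,
\begin{equation}\label{Rlin}
R=-(W_{tt}-W_{xx}+h_0W\cos Q_1)+V_1\sin Q_1+O_{L^2}(\sigma^2).
\end{equation}

We shall use the symmetric form
\[
B(\bz,\by)=\int z_2y_2+z_{1x}y_{1x}+h\cos Q_1\,z_1y_1+v(z_2y_{1x}+y_2z_{1x}),
\]
and the form $\bar B$ obtained from it by replacing $h$ with $\bar h$. Then $\bar B(\bz,\by)=\Omega(\mathcal L\bz,\by)$, where
\[
\mathcal L\bz=(z_2+vz_{1x},\ z_{1xx}-\bar h\cos Q_1\,z_1+vz_{2x}).
\]
Differentiating the travelling wave equation gives $\mathcal L\bT_1=0$ and $\mathcal L\bT_2=-(\partial_pv)\bT_1$. So for $\bz$ as in \eqref{dec},
\begin{equation}\label{Bfacts}
\bar B(\bz,\bT_i)=0,\qquad B(\bz,\bz)\gtrsim\|\bz\|^2 .
\end{equation}
To see the inequality, write
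\[
\bar B(\bz,\bz)=\int(z_2+vz_{1x})^2+(1-v^2)\int z_{1x}^2+\kappa^2(1-2\sech^2\kappa\xi)z_1^2 .
\]
The operator in the last integral has spectrum $\{0\}\cup[\kappa^2,\infty)$. Thus $\bar B$ is coercive modulo its kernel $\bT_1$, which is excluded by $\Omega(\bT_2,\bz)=0$. To pass to $B$, split $\bz$ with a quadratic partition of unity at $|\xi|\sim\sqrt L$. On the inner piece $h=\bar h+O(L^{-1/2})$, and on the outer piece $h\cos Q_1\ge m^2/2$. The errors are $O(L^{-1/2})\|\bz\|^2$.

\subsection{The energy balance}

\begin{lemma}\label{l:en}
If $\|\bz\|\le\beta$, then $\kappa=1+O(b)$. If also $\|\bz\|\lesssim\sigma$, and $X$ is at distance at least $\ell$ from the supports of $(W,W_t)$ and $V_1$, then
\[
p^2=\bar V(X)+\vin^2-\tfrac14E_W+O(\beta\sigma),\qquad E_W=\tfrac12\int W_t^2+W_x^2+h_0W^2 .
\]
\end{lemma}

\begin{proof}
Direct calculation gives
\begin{align*}
E(\bQ)&=8\kappa+2\int(\bar V(X)-V(x))\sech^2(\kappa\xi)\,dx,\\
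E'(\bQ)\by&=vP'(\bQ)\by+\int(h-\bar h)\sin Q_1\,y_1\,dx .
\end{align*}
The contribution of $\bar V(X)-V_0$ to the first integral vanishes at $\kappa=1$ and is $O(\sigma|\kappa-1|)$. Also $E'(\bQ)\bz=O(\sigma\|\bz\|)$, because $P'(\bQ)\bz=0$. The contribution of $V_1$ to $E(\bQ)$ and the term $E'(\bQ)(W,W_t)$ are $O(b)$, and the terms of higher order are $O(\beta^2)$. This proves the first claim. Under the additional hypotheses the two $O(b)$ terms are negligible, and the higher terms equal $E_W+O(\beta\sigma)$. Hence $8(\kappa-1)=4\vin^2-E_W+O(\beta\sigma)$. Now use $p^2=\bar V+\kappa^2-1$.
\end{proof}

\subsection{The remainder}

\begin{proposition}\label{p:mod}
Suppose that $\|\bz\|\le\beta$ and $\rho\le\sigma$ on some time interval, and put $\rho_*=\rho+\sigma^2+\|\bz\|^2$. Then
\[
\dot X=v+O(\sigma),\qquad \dot p=\tfrac12\bar V'(X)+O(\sigma|\kappa-1|+\rho_*),
\]
and $\dot X=v+O(\rho_*)$ when $|X|\le L/2$. Suppose also that the interval has length $O(L)$, that $p$ does not change sign on it, that $\int\rho\,dt=O(\sigma)$, and that $\|\bz\|=O(\sigma)$ initially. Then $\|\bz\|=O(\sigma)$ throughout.
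\end{proposition}

\begin{proof}
\emph{The equation for $\bz$.} Let $\Phi(U,z)=\cos U-\cos(U+z)-z\sin U$. Its derivatives are $\Phi_z=\sin(U+z)-\sin U$ and $\Phi_U=\Phi_z-z\cos U=O(z^2)$. Substituting \eqref{dec} in \eqref{pde} gives
\[
\partial_tz_1=z_2+r_1,\qquad \partial_tz_2=z_{1xx}-h\Phi_z(U,z_1)+r_2+R,
\]
where
\[
\br=(\dot X-v)(\bT_1-\bS)-\dot p\,\bT_2+\bg,\qquad
\bg=-v\bS+\bigl(0,(V_0(x)-\bar V(X))\sin Q_1\bigr).
\]
The vector $\bg$ is localized of size $\sigma$, and is negligible if $|X|\le L/2$. Write $\bg=\alpha_1\bT_1+\alpha_2\bT_2+\bg^\perp$ with $\Omega(\bT_i,\bg^\perp)=0$. An integration by parts gives
\[
8\alpha_2=P'(\bQ)\bg=2\int V_0'\sech^2(\kappa\xi)\,dx=4\bar V'(X)+O(\sigma|\kappa-1|).
\]
Let $\nabla=\partial_t+v\partial_x$ and $\mathcal N=\bar h\cos Q_1\,z_1-h\Phi_z$. Then $\nabla\bz=\mathcal L\bz+\br+(0,R+\mathcal N)$, so
\begin{equation}\label{test}
\frac d{dt}\Omega(\bz,\by)=\bar B(\bz,\by)+\Omega(\br,\by)-\int(R+\mathcal N)y_1+\Omega(\bz,\nabla\by).
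\end{equation}
We have $|h\cos U-\bar h\cos Q_1|\lesssim\sigma(1+|\xi|)$. If $\by$ is localized of size $s$, the integral in \eqref{test} is therefore $O(s\rho_*)$.

\emph{The parameters.} Take $\by=\bT_i$ in \eqref{test}, use \eqref{Bfacts}, and put $\Delta=|\dot X-v|+|\dot p|$. Since $\|\nabla\bT_i\|\lesssim\Delta+\sigma$,
\[
|\dot X-v+\alpha_1|+|\dot p-\alpha_2|\lesssim\rho_*+(\sigma+\|\bz\|)\Delta .
\]
It follows that $\Delta\lesssim\sigma$, and then that the right side is $O(\rho_*)$. This proves the first assertions. It also shows that $\dot v=O(\sigma)$ and that $\br$ is localized of size $\sigma$.

\emph{The Lyapunov functional.} Let
\[
\mathcal F=\int\tfrac12z_2^2+\tfrac12z_{1x}^2+h\Phi(U,z_1)+vz_2z_{1x}.
\]
By \eqref{Bfacts}, $\mathcal F$ is comparable to $\|\bz\|^2$. Differentiate in time, and use
\[
-\int h\Phi_zz_{1x}=\int h'\Phi+h\Phi_UU_x,\qquad \nabla U+r_1=\nabla W .
\]
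The result is
\[
\dot{\mathcal F}=\int\Bigl(h\Phi_U\nabla W+vh'\Phi+\dot v\,z_2z_{1x}\Bigr)+\int R(z_2+vz_{1x})+\bar B(\bz,\br)+O(\sigma^2\|\bz\|).
\]
The last error comes from replacing $h\cos U$ by $\bar h\cos Q_1$. The first integral is $O(\sigma\|\bz\|^2)$, and the second is $O(\rho\|\bz\|)$. By \eqref{Bfacts}, $\bar B(\bz,\br)=\bar B(\bz,\bg^\perp)+O(\sigma^2\|\bz\|)$.

The term $\bar B(\bz,\bg^\perp)$ is nearly a time derivative. Take $\by=\bg^\perp$ in \eqref{test}. We have $\Omega(\br,\bg^\perp)=-(\dot X-v)\Omega(\bS,\bg^\perp)=O(\sigma^3)$. Regarded as a function of $(\xi,X,p)$, the vector $\bg^\perp$ has derivatives of size $\sigma$ in $\xi$ and $p$, and of size $\sigma^2+\sigma\varpi(X)$ in $X$, in the norm of $L^2\times L^2$. So $\nabla\bg^\perp=O(\sigma^2+\sigma|\dot X|\varpi)$ in that norm. For a large constant $C$, the functional
\[
\mathcal G=\mathcal F-\Omega(\bz,\bg^\perp)+C\sigma^2
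\]
is comparable to $\|\bz\|^2+\sigma^2$, and we have shown that
\[
|\dot{\mathcal G}|\lesssim\sigma\mathcal G+\bigl(\rho+\sigma|\dot X|\varpi(X)\bigr)\mathcal G^{1/2}.
\]
Since $p$ has one sign and $\dot X=p/\kappa+O(\sigma)$, we have $\int|\dot X|\varpi\,dt\le\int_{\mathbb R}\varpi\,dX+O(\sigma L)=O(1)$. Gronwall's inequality gives $\mathcal G=O(\sigma^2)$.
\end{proof}

\section{Determination of the critical velocity}\label{s:vc}

On the floor of the well the kink is close to $K(s)$, where $s=x-ct$. The linear response to the ripple then solves
\[
\mathcal PW=V_1\sin K(s),\qquad \mathcal P=\partial_t^2-\partial_x^2+m^2\cos K(s).
\]
We first ignore the envelope $\chi$. Since $e^{-iqx}=e^{-iqs}e^{-imt}$, the equation $\mathcal P(e^{-imt}f(s))=e^{-iqx}\sin K(s)$ reads
\[
-m^2f''+2imcf'-2m^2\sech^2(s)f=F(s):=e^{-iqs}\sin K(s).
\]
Its homogeneous solutions are
\[
f_0=m\tanh s+ic,\qquad f_1=(m\tanh s-ic)e^{ik_1s}.
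\]
Far from the kink, $f_0$ gives a wave with wavenumber $0$ and frequency $m$. The solution $f_1$ gives a wave with wavenumber $k_1$, frequency $\omega$ and group velocity $k_1/\omega>c$. Using $|f_0|=|f_1|$ and $f_1'\bar f_1-f_0'\bar f_0=2ic/m$, one checks that
\[
f=\frac{i}{2mc}\Bigl(f_0\int_s^\infty\bar f_0F+f_1\int_{-\infty}^s\bar f_1F\Bigr)
\]
is a solution. Up to errors $O(e^{-|s|})$, it equals $A_0f_0$ as $s\to-\infty$ and $A_1f_1$ as $s\to+\infty$.

To find the constants, note that $\sin K=-2\sech s\tanh s$, and let $I(k)=\pi\sech(\pi k/2)$. The integrals of $e^{-iks}\sech s$ against $1$, $\tanh s$ and $\tanh^2s$ are $I$, $-ikI$ and $\frac12(1-k^2)I$. With $k=q+k_1=\omega/c$ this gives
\begin{align*}
\int\bar f_0F&=\bigl(m(q^2-1)+2cq\bigr)I(q)=mc^{-2}I(q),\\
\int\bar f_1F&=\bigl(m(k^2-1)-2ck\bigr)I(k)=mc^{-2}I(k).
\end{align*}
Therefore
\begin{equation}\label{A}
A_0=\frac{i\pi}{2c^3}\sech\frac{\pi m}{2c},\qquad A_1=\frac{i\pi}{2c^3}\sech\frac{\pi\omega}{2c}.
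\end{equation}

\subsection{The waves between crossings}

Define a standing wave with complex amplitude $a=O(1)$, and an outgoing packet, by
\begin{align*}
W^{\rm st}_a&=b\,\chi(x/\ell)\re\bigl(ae^{-imt}\bigr),\\
W^{\rm rad}&=b\re\Bigl[A_1(m-ic)\sqrt{\frac{k_1}{k(x)}}\;\chi\Bigl(\frac{k_1(t-\tau(x))}{m\ell}\Bigr)e^{i\int_0^xk-i\omega t}\Bigr].
\end{align*}
Here $k(x)^2=\omega^2-1+\bar V(x)$ and $\tau(x)=\int_0^x\omega/k$.

\begin{lemma}\label{l:free}
Both waves satisfy \eqref{Wsize} and $\|W_{tt}-W_{xx}+h_0W\|_{L^2}\lesssim\sigma^2$ for all $t$. Their energies $E_W$ are $4D|a/A_0|^2+O(b^2)$ and $4\theta D+O(b^2)$.
\end{lemma}

\begin{proof}
The residual of $W^{\rm st}_a$ has norm $O(b\ell^{-3/2})$. Write the packet as $b\re(He^{i\int k-i\omega t})$. The amplitude satisfies $2(\omega H_t+kH_x)+k'H=0$, so the residual has modulus at most $b\,|H_{tt}-H_{xx}+(\bar V-V_0)H|$. This is $O(b\ell^{-2}+b\sigma\varpi(x))$ on a set of length $O(\ell)$. Both norms are thus $O(L^{-13/6})$.

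Up to $O(b^2)$, the energies are $\frac12m^2|a|^2\beta^2$ and
\[
\tfrac12\omega^2b^2\int|H|^2\,dx=\tfrac12m\omega|A_1|^2\beta^2,
\]
where we used $dx=(k/\omega)\,d\tau$. Now compare \eqref{A} with \eqref{Dtheta}.
\end{proof}

A kink of small velocity $\vin$ has kinetic energy $4\vin^2$, and its first crossing will cost $4(1+\theta)D$. This is the origin of $v_c$.

To see that $\theta<1$, write $\theta=g(s_1)/g(s_0)$ with $g(s)=s\sech^2s$ and $s_0=\pi m/2c<s_1=\pi\omega/2c$. If $s_0\ge1$, it suffices that $g$ decreases on $[1,\infty)$. If $s_0<1$, then $s_0s_1=\pi^2(1+c^2)/4c^2>4$, so $s_1>4$ and
\[
g(s_0)>0.4\,s_0>1.6/s_1>4s_1e^{-2s_1}>g(s_1).
\]

\subsection{The wave during a crossing}

Fix a large constant $\Lambda$. Use a smooth cutoff to write $f=f_-+f_+$, with $f_-=0$ for $s\ge1$ and $f_+=0$ for $s\le-1$. Let $x_e=(k_1t-\omega x)/m=ct-\omega s/m$. For $Z=O(1)$ and $|t|\le\Lambda\ell/c$ define
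\begin{equation}\label{Wcross}
W=b\re\Bigl\{e^{-imt}\Bigl[\chi(x/\ell)\bigl(Zf_0(s)+f_-(s)\bigr)+\chi(x_e/\ell)f_+(s)\Bigr]\Bigr\}.
\end{equation}

\begin{lemma}\label{l:cross}
This function satisfies \eqref{Wsize} and $\|\mathcal PW-V_1\sin K(s)\|_{L^2}\lesssim b/\ell$. Up to negligible errors, $W$ and $W_t$ agree
\begin{itemize}
\item at $t=-\Lambda\ell/c$, with those of $W^{\rm st}_{a}$, where $a=Z(m+ic)$;
\item at $t=\Lambda\ell/c$, with those of $W^{\rm st}_{a'}+W^{\rm rad}$, where $a'=(Z+A_0)(-m+ic)$.
\end{itemize}
\end{lemma}

\begin{proof}
Each term of \eqref{Wcross} is an envelope $H$ times a carrier $\Theta$, and
\[
\mathcal P(H\Theta)=H\mathcal P\Theta+2(H_t\Theta_t-H_x\Theta_x)+(H_{tt}-H_{xx})\Theta .
\]
The last term is $O(\ell^{-3/2})$ in $L^2$. As $s\to\pm\infty$, each carrier tends exponentially to zero or to a plane wave whose group velocity is the velocity of its envelope. The middle term is therefore $O(\ell^{-1}e^{-|s|})$. Finally $\mathcal P(e^{-imt}f_0)=0$, while the functions $\mathcal P(e^{-imt}f_\pm)$ are $O(e^{-|s|})$ and have sum $e^{-iqx}\sin K(s)$. Since $|x_e-x|\lesssim|s|$, replacing $\chi(x_e/\ell)$ by $\chi(x/\ell)$ in the first term costs $O(1/\ell)$ in $L^2$.

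At the two end times, $|s|\ge\ell$ on the supports of both envelopes. The sign of $s$ there is positive initially for $\chi(x/\ell)$ and negative for $\chi(x_e/\ell)$, and the signs are reversed at the end. The limits of $f_0$ and $f_\pm$ now give the last claim.
\end{proof}

\section{Solutions near $|X|=\infty$}\label{s:inf}

The estimates of section~\ref{s:mod} last for a time $O(L)$. To prove escape we need a quantity that the remaining waves cannot change, however long they act. Put $d=|X|-2L$ and $d_0=\log^2L$.

\begin{proposition}\label{p:far}
Take $W=0$ in \eqref{dec}. Suppose that at time $t_*$ we have $d\ge d_0-1$, $\|\bz\|\lesssim\beta$ and $\beta\lesssim|p|\lesssim\beta$. Then for $t\ge t_*$, as long as $d\ge d_0/2$,
\[
\|\bz(t)\|\lesssim\|\bz(t_*)\|+L^{-10},\qquad \dot X=p(t_*)+O(\beta^2).
\]
In particular, a kink that is moving outward continues to do so for all time.
\end{proposition}

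\begin{proof}
Write $O_*$ for a quantity bounded by $L^Ce^{-d/2}$. Assume provisionally that $\|\bz\|\le\beta^{3/4}$ and $|p-p(t_*)|\le\frac12|p(t_*)|$. In \eqref{test} with $\by=\bT_i$, all terms that contain $V$ or $\bar V$ are $O_*$. Hence
\begin{equation}\label{farX}
\dot X=v+O(\|\bz\|^2)+O_* .
\end{equation}
So $X$ is monotone with $|\dot X|\gtrsim\beta$, and $\int O_*\,dt\le L^{-20}$. Expanding $E$ as in Lemma~\ref{l:en}, and using \eqref{Bfacts} and the smallness of $v$, we also get
\begin{equation}\label{farE}
E=8\sqrt{1+p^2}+\Xi+O_*,\qquad \|\bz\|^2\lesssim\Xi\lesssim\|\bz\|^2 .
\end{equation}

At each time, consider the following B\"acklund equation for $\phi\in H^1$ and $\lambda\in\mathbb R$:
\begin{equation}\label{BT}
\phi_x+u_t-\lambda S_-+\lambda^{-1}S_+=0,\qquad S_\pm=\sin\frac{u\pm\phi}2 .
\end{equation}
For an exact free kink it is solved by $\phi=0$ and $\frac12(\lambda^{-1}-\lambda)=p$. There the derivative of the left side in $\phi$ is $\partial_x-\kappa\tanh\kappa\xi$. This operator is injective from $H^1$ to $L^2$, and its range is the orthogonal complement of $\sech\kappa\xi$. The derivative in $\lambda$ is a nonzero multiple of $\sech\kappa\xi$. By the implicit function theorem, \eqref{BT} determines $\phi$ and $\lambda$ as smooth functions of $(u,u_t)$ in a uniform neighborhood of the slow kinks.

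Put $\Pi=\frac12(\lambda^{-1}-\lambda)$. At a free kink, the first variation of $\Pi$ in a direction $\by$ is a multiple of
\[
\int(y_2-p\,y_1\tanh\kappa\xi)\sech\kappa\xi\,dx=-\frac1{2\kappa}P'(\bQ)\by .
\]
Since $P'(\bQ)\bz=0$, and $\bQ$ is within $O_*$ of a free kink,
\begin{equation}\label{farP}
\Pi=p+O(\|\bz\|^2)+O_* .
\end{equation}

Now let $C_\pm=\cos\frac{u\pm\phi}2$, $\Gamma=\frac12(\lambda C_-+\lambda^{-1}C_+)$ and $\psi=\lambda S_-+\lambda^{-1}S_+-u_x$. Differentiate \eqref{BT} in $t$ and $\psi$ in $x$, and use $C_-S_++C_+S_-=\sin u$. This gives
\[
(\partial_x+\Gamma)(\phi_t-\psi)=\dot\lambda\,(S_-+\lambda^{-2}S_+)-(u_{tt}-u_{xx}+\sin u).
\]
Multiply by $\Psi=\exp\int_X^x\Gamma$ and integrate. The left side disappears, and by \eqref{pde}
\[
\dot\lambda\int\Psi\,(S_-+\lambda^{-2}S_+)=\int\Psi\,V\sin u .
\]
Uniformly in $x$ we have $\Gamma=-\tanh\xi+o(1)$ and $S_\pm=\sech\xi+o(1)$. Thus $\Psi\lesssim e^{-|\xi|/2}$, and the integral on the left is bounded below. Hence $\dot\lambda=O_*$, and $\Pi$ is constant up to $O(L^{-20})$.

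By \eqref{farE} and \eqref{farP}, the quantity $E-8\sqrt{1+\Pi^2}$ is comparable to $\|\bz\|^2$, up to $O_*$. This gives the bound on $\bz$. Then \eqref{farP} gives $p=p(t_*)+O(\beta^2)$, and \eqref{farX} gives $\dot X$. These bounds improve the provisional ones, which therefore persist.
\end{proof}

\section{Construction of solutions near the separatrix}\label{s:constr}

\subsection{Crossings and excursions}

We now prove Theorem~\ref{t:map}. The motion is divided into \emph{crossings}, when $|X|$ is less than about $\Lambda\ell$, and \emph{excursions}. In each piece we choose $W$, assume provisionally that $\|\bz\|\le\beta$, and recover $\|\bz\|=O(\sigma)$. The provisional bounds then persist by continuity. Successive choices of $W$ differ by negligible terms, and so do the corresponding $X,p,\bz$. The number of pieces is bounded in terms of $J$. Throughout, $\|u-K(\cdot-X)\|_{H^1}\lesssim\beta$, so $Y=X+O(\beta)$.

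Equation \eqref{pde} has the symmetry $u\mapsto2\pi-u(-x,t)$. It reverses $X$ and $p$ and changes the sign of the amplitude $a$. We use it to treat motion to the left.

\paragraph{1. The approach.} Take $W=0$. By Proposition~\ref{p:far} the kink reaches $d=d_0$ with $\|\bz\|\lesssim L^{-10}$. From there $\rho$ is negligible, and Proposition~\ref{p:mod} and Lemma~\ref{l:en} give $\|\bz\|\lesssim\sigma$ and $p^2=\bar V+\vin^2+O(\beta\sigma)$ for a time $O(L)$. In particular $p$ stays positive and $p\gg\sigma$. The kink reaches $X=-\Lambda\ell$ within a time bounded by a fixed multiple of
\begin{equation}\label{slide}
\int_0^{2L+d_0}\frac{dX}{\sqrt{\bar V+\beta^2}}\lesssim L+\frac{d_0}{\beta}\lesssim L .
\end{equation}

\paragraph{2. A crossing.} Define $t_j$ so that the $j$th crossing begins at time $t_j-\Lambda\ell/c$, when $|X|=\Lambda\ell$. Say that the kink moves to the right. Let $W$ be \eqref{Wcross}, with $t$ replaced by $t-t_j$ and $Z$ chosen to match the standing wave already present. Add to it the packets emitted earlier, which are far from the kink by step 3.

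Put $e=|X-c(t-t_j)|$. By Lemma~\ref{l:en}, $\kappa=1+O(b)$, so $v=c+O(b)$. By \eqref{Rlin} and Lemmas~\ref{l:free} and~\ref{l:cross},
\[
\rho\lesssim b/\ell+\sigma^2+b(e+b).
\]
As long as $e\le1$, this is $O(b)$, and Proposition~\ref{p:mod} gives $\dot X=c+O(b)$. Hence $e\lesssim b\ell\ll1$ throughout the crossing. It follows that $\int\rho\,dt\lesssim b^2\ell^2=\sigma$, and so $\|\bz\|\lesssim\sigma$.

The crossing ends at time $t_j+\Lambda\ell/c$. It has added one packet and changed the standing wave. Write $m+ic=e^{i\alpha}$, and let $a_j$ be the amplitude after the $j$th crossing, with $a_0=0$. Lemma~\ref{l:cross} and the symmetry give
\[
a_j=-e^{-2i\alpha}a_{j-1}+(-1)^je^{-i\alpha}A_0e^{imt_j}.
\]
If we set
\begin{equation}\label{defphi}
a_j=(-1)^je^{-i\alpha}A_0e^{imt_j}\zeta_j,\qquad \varphi_j=m(t_{j+1}-t_j)+2\alpha-\pi,
\end{equation}
this becomes the recursion for $\zeta_j$ in \eqref{map}.

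\paragraph{3. An excursion.} Say that the kink leaves the $j$th crossing to the right. Let $W$ be the sum of $W^{\rm st}_{a_j}$ and the $j$ packets. The packets stay ahead of the kink. Indeed $\dot X^2=\bar V(X)+o(1)$, whereas their group velocity $k/\omega$ satisfies
\[
k^2/\omega^2-\bar V=(1-\bar V)(1-\omega^{-2})\ge m^2(1-\omega^{-2})>0 .
\]
So for each $i\le j$ the quantities $t-t_i\mp\tau(X(t))$ increase at a rate bounded below. If $\Lambda$ is large, the kink therefore stays at distance at least $\ell$ from all the waves. The waves also have disjoint supports, since successive $t_i$ differ by more than $L$.

By \eqref{Rlin} and Lemma~\ref{l:free}, $\rho\lesssim\sigma^2$ and $E_W=4D(|\zeta_j|^2+j\theta)+O(b^2)$. On any interval of length at most $C_0L$ in which $p$ changes sign at most once, Proposition~\ref{p:mod} and Lemma~\ref{l:en} give $\|\bz\|\lesssim\sigma$ and
\begin{equation}\label{red}
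\dot X=p+O(\sigma),\qquad \dot p=\tfrac12\bar V'(X)+O(\sigma^2),\qquad p^2=\bar V(X)+\cE_j+O(\beta\sigma).
\end{equation}
Steps 4 and 5 show that the excursion is such an interval. For large $L$, their bounds on its duration do not depend on $C_0$, so $C_0$ can be fixed in advance. Whatever the value of $\cE_j$, the kink reaches $X=3L/2$ and completes the $j$th bounce.

\paragraph{4. Escape.} Let $\cE_j\ge\eta D$. By \eqref{red}, $p$ stays positive. By \eqref{slide}, the kink reaches $d=d_0$ in a time $O(L)$, with $p=\sqrt{\cE_j}+O(\sigma)$. Now decompose with $W=0$. This changes $X$ and $p$ negligibly, because the waves are far from the kink, and the new remainder has norm $O(\beta)$. Proposition~\ref{p:far} proves part (a).

\paragraph{5. Return.} Let $\cE_j=-M^2\le-\eta D$. Then $M$ is comparable to $\beta$. For $X\le3L/2$ we have $|\dot X|=\sqrt{\bar V}+O(\sigma)$. The travel time between $X=0$ and $X=3L/2$, in either direction, is thus
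\[
\int_0^{3L/2}\frac{dX}{\sqrt{V_0}}+O(1)=(3-\sqrt2)\frac Lc+O(1).
\]
For $X\ge3L/2$ we have $\bar V=\frac12c^2\sigma\log(1+e^{2(2L-X)})$ up to a negligible term, and the same holds for the derivative. Hence
\[
\dot p=-G(\bar V)+O(\sigma^2),\qquad G(y)=\tfrac12c^2\sigma\bigl(1-e^{-2y/(c^2\sigma)}\bigr).
\]
Here $\bar V=p^2+M^2+O(\beta\sigma)\gtrsim\beta^2$, so $G(\bar V)\gtrsim\beta^2\gg\sigma^2$. Thus $p$ decreases strictly until the kink is back at $3L/2$. It runs from $c/\sqrt2+O(\sigma)$ to $-c/\sqrt2+O(\sigma)$. Since
\[
\frac1{G(y)}=\frac1y+\frac{2L}{c^2}+O\bigl(\min\{L,y^{-1}\}\bigr),
\]
we obtain
\[
\Bigl|\frac{dt}{dp}\Bigr|=\frac1{p^2+M^2}+\frac{2L}{c^2}+O\Bigl(\min\{L,p^{-2}\}+\frac{\beta\sigma}{(p^2+M^2)^2}+1\Bigr).
\]
The integral over $p$ is $\pi/M+2\sqrt2L/c+O(L^{1/2}+\sigma\beta^{-2})$. Adding the two travel times gives
\[
t_{j+1}-t_j=\frac{6L}c+\frac\pi M+O(L^{2/3}).
\]
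With \eqref{defphi} this is \eqref{phase}. Each $t_j$ is defined by a transversal hitting time, so by induction it is continuous in $\vin$. The next crossing now begins, and Theorem~\ref{t:map} is proved.\qed

\subsection{The two-bounce windows}

Part (i) of Theorem~\ref{t:win} is the case $j=1$, since $\cE_1=\vin^2-v_c^2$. For (ii), note that
\[
\cE_2=\vin^2-2\theta D-4D\sin^2(\varphi_1/2),\qquad
\varphi_1=2\pi n_0+\frac{\pi m}{\sqrt{v_c^2-\vin^2}}+O(L^{2/3}).
\]
The explicit part of $\varphi_1$ equals $2\pi n$ at $\vin=v_n$, and its derivative there is comparable to $L^{5/3}$. By continuity, $\varphi_1=2\pi n$ at some velocity $v_n+O(L^{-1})$. At that velocity $\cE_2=\vin^2-2\theta D$. Theorem~\ref{t:map}(a), with a smaller $\eta$, shows that the kink is reflected there and at all nearby velocities.

Between the velocities found for two different $n$ lies one at which $\varphi_1$ is an odd multiple of $\pi$. There $\cE_2\le-2D$, so the kink makes a third bounce. The windows are therefore distinct. Since $\theta<1$, the admissible range of $v_n$ is not empty, and it contains at least a constant times $1/\beta=L^{5/6}$ values of $n$.\qed

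\subsection{Windows with more bounces}

Let $N\theta<1+\theta$. Choose $w_0\in(N\theta,1+\theta)$ and a small $\nu>0$ such that, for $w_0\le w\le w_0+\nu$,
\[
w-(1-\nu)^2-\theta\le-\nu,\qquad w-\nu^2-N\theta\ge\nu .
\]
Let $I_1$ be the interval of velocities with $w_0\le\vin^2/D\le w_0+\nu$. We construct intervals $I_1\supset\dots\supset I_{N-1}$ with three properties. On $I_j$ we have $\bigl||\zeta_j|-1\bigr|\le\nu$ and $\re\zeta_j>0$, and the values of $\cE_j$ at the two ends of $I_j$ differ by at least $\nu D$. The interval $I_1$ has these properties.

On $I_j$ we have $\cE_j\le-\nu D$. By \eqref{phase}, $\varphi_j$ changes by at least a constant times $L^{5/6}$ across $I_j$, while $\arg\zeta_j$ is continuous and bounded. Hence $\varphi_j-\arg\zeta_j$ covers a full period. So $|\zeta_{j+1}|$ takes a value at most $\nu$ and a value at least $2-\nu$.

If $j<N-1$, choose $I_{j+1}\subset I_j$ on which $|\zeta_{j+1}|$ runs between $1-\nu$ and $1+\nu$. Then
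\[
\re\zeta_{j+1}=\tfrac12\bigl(1+|\zeta_{j+1}|^2-|\zeta_j|^2\bigr)>0,
\]
and the values of $\cE_{j+1}$ at the ends differ by at least $(4\nu-\nu)D$. If $j=N-1$, choose instead a velocity with $|\zeta_N|\le\nu$. There $\cE_N\ge\nu D$. Theorem~\ref{t:map} shows that this velocity lies in an $N$-bounce window, which proves (iii).\qed

The condition cannot be weakened within the scope of Theorem~\ref{t:map}. If $(N-1)\theta>1$ and $\vin\le v_c$, then $\cE_N\le D(1-(N-1)\theta)<0$, and the kink does not escape at the $N$th bounce.

\subsection{Arrays of point impurities}

To prove Theorem~\ref{t:array}, fix $L$ so that \eqref{V} has at least $n_*$ two-bounce windows, and fix $X_0$. Select $n_*$ of the reflected velocities found above, and the velocities between them that give a third bounce. Consider nonnegative measures $\tilde V$ on $[-2L,2L]$ with the same mass as $V$. Write $\tilde V-V=\mathcal D'$, with $\mathcal D$ supported in $[-2L,2L]$. Sums of arbitrarily weak point impurities make $\|\mathcal D\|_{L^2}$ as small as we like.

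On bounded time intervals, the solution depends continuously on $(\vin,\mathcal D)\in\mathbb R\times L^2$ in the energy norm. To see this, use d'Alembert's formula, which defines the solution for any such measure. It expresses $u_t\pm u_x$ through integrals of the source along characteristics. These are bounded in terms of the mass of $\tilde V$, so $\sin u$ is Lipschitz. In the difference of two solutions, the term containing the difference of the measures can then be integrated by parts. Gronwall's inequality gives uniform convergence of $u$, and the formula for $u_t\pm u_x$ gives convergence in $L^2$.

For small $\mathcal D$, each selected solution therefore makes the same bounces as before, up to the time when it completes its third bounce or leaves through $d=d_0$. So do the solutions with nearby velocities.

It remains to apply Proposition~\ref{p:far}. Keep the functional $E$ and the family $\bQ$ defined from $V$. The proof uses the potential in the equation only through its support, its mass, and the conservation of $E$ up to $O(L^{-20})$. The energy conserved for $\tilde V$ differs from $E$ by $\int\mathcal D\,u_x\sin u=O(\|\mathcal D\|_{L^2})$. Hence the proposition holds uniformly for Lipschitz $\tilde V$ with $\mathcal D$ small. By the continuity just shown, its bounds on $X$ and $\bz$ pass to measures. The selected reflections persist for all time, and are still separated by velocities with a third bounce.\qed

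\section{Conclusions}\label{s:concl}

For the defects \eqref{V}, the resonance mechanism that Goodman and Haberman analyzed in an ODE model holds in the sine-Gordon field equation. Radiation enters through the single number $\theta$, which is computed and not fitted. It accounts for two features that a conservative two-mode model lacks. First, a reflected kink is slower than the incoming one even at the center of a window, as in the PDE simulations discussed in~\cite{GH04}. Second, the hierarchy described by the map ends after about $1+1/\theta$ bounces. As $c\to1$ we have $\theta\to0$, and the conservative map is recovered.

Several questions remain. Theorem~\ref{t:map} covers velocities comparable to $v_c$, a bounded number of bounces, and energies $\cE_j$ that are not too close to zero. It does not give the widths of individual windows, and it does not show that kinks between the windows stay trapped forever. The windows of a single point impurity of moderate strength, as observed in~\cite{FKV}, still lack a proof.

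\end{document}
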